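# Kudla's arithmetic Siegel–Weil formula at all primes and all levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be an arbitrary even lattice of signature $(m-2,2)$, with $m\ge3$. We consider the special cycles of top codimension and positive definite index on a normal model over $\mathbb Z$ of the GSpin Shimura variety of $L$. We prove that their arithmetic degrees are, up to one constant, the Fourier coefficients of the central derivative of the standard incoherent Eisenstein series. There is no hypothesis at $2$ or at the primes dividing the discriminant, and there are no correction terms.

## 1. Introduction

### 1.1. The theorem

For a quadratic form $Q$, put $(x,y)=Q(x+y)-Q(x)-Q(y)$. A lattice is *integral* (or *even*) if $Q$ takes integral values on it. We write $U$ for the hyperbolic plane. The moment matrix of a tuple $x$ is $Q(x)=\frac12((x_i,x_j))$.

Let $L$ be an even lattice of signature $(m-2,2)$ with $m\ge 3$, and put $n=m-1$. Let $\mathrm{Sh}_L$ be the Shimura stack over $\mathbb Q$ for $\mathrm{GSpin}(L_{\mathbb Q})$ with level $K_L=\mathrm{GSpin}(L_{\mathbb Q})(\mathbb A_f)\cap C(\widehat L)^\times$, where $C$ denotes the Clifford algebra.

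Choose a primitive embedding of $L$ in an even unimodular lattice $H$ of signature $(2r-2,2)$ with $r\ge m$. Such embeddings exist by [Ni]. Put $\Lambda=L^\perp$. The stack $\mathrm{Sh}_H$ has a smooth canonical model $\mathcal M$ over $\mathbb Z$ [Ki, KM]. It carries a Kuga–Satake abelian scheme $A$, and every $\mathcal M$-scheme $Y$ has a group $V(A_Y)$ of special endomorphisms.

Let $\mathcal M_L$ be the normalization of $\mathcal M$ in $\mathrm{Sh}_L$. Then $\Lambda\subset V(A_{\mathcal M_L})$. For $\mu\in(L^\vee/L)^n$, choose $\tilde\mu_i\in\Lambda^\vee$ with $\mu_i+\tilde\mu_i\subset H$. For positive definite $T\in\mathrm{Sym}_n(\mathbb Q)$, the special cycle $\mathcal Z(T,\mu)\to\mathcal M_L$ classifies tuples
$$x\in V(A_Y)_{\mathbb Q}^n,\qquad Q(x)=T,\quad x_i\perp\Lambda,\quad x_i+\tilde\mu_i\in V(A_Y).$$
These are the constructions of [AGHM, §4], applied without assuming that $L$ is maximal. At primes where $L$ is maximal they give the usual model. Where $L$ is self-dual, this is the smooth canonical model.

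The stack $\mathcal Z(T,\mu)$ is proper, has empty generic fibre, and is locally an intersection of $n$ Cartier divisors. Let $\deg_p\mathcal Z(T,\mu)$ be the Euler characteristic at $p$ of the derived tensor product of their structure sheaves. It is computed on a neat prime-to-$p$ level cover and divided by the degree of the cover.

Next we fix the local densities. Let $B$ be a nondegenerate integral $\mathbb Z_\ell$-lattice and let $\mu\in(B^\vee/B)^a$. Give volume one both to $B^a$ and to the half-integral symmetric matrices. This induces a measure on each fibre $Q^{-1}(T)$ with $T$ nonsingular. Let $\mathrm{Den}(B,\mu,T)$ be the volume of $Q^{-1}(T)\cap(\mu+B^a)$. There is a polynomial $\mathrm{Den}(X;B,\mu,T)$ whose value at $X=\ell^{-j}$ is $\mathrm{Den}(B\perp U^j,\mu,T)$ for all $j\geq0$. We write $\mathrm{Den}'$ for its derivative at $X=1$.

For $B=L_\ell$ and $a=n$, a nonempty fibre is a principal homogeneous space under $\mathrm{SO}(L_{\mathbb Q_\ell})$. Its measure comes from a Haar measure independent of $T$. This is the *local Siegel–Weil formula* [BY, §2.2]. Let $\nu_\ell(L)$ be the volume of the subgroup $\overline K_{L,\ell}$ that preserves $L_\ell$ and acts trivially on $L_\ell^\vee/L_\ell$. The product $\nu(L)=\prod_\ell\nu_\ell(L)$ converges absolutely.

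**Theorem A.** *For every $L$, every prime $p$, every positive definite $T\in \mathrm{Sym}_n(\mathbb Q)$ and every $\mu\in (L^\vee/L)^n$,*
$$\deg_p\mathcal Z(T,\mu)=-\frac1{\nu(L)}\,\mathrm{Den}'(L_p,\mu,T)\prod_{\ell\ne p}\mathrm{Den}(L_\ell,\mu,T).$$

Let $E(\tau,s,\varphi_\mu)$ be the incoherent Eisenstein series of genus $n$ and weight $m/2$ attached to the standard section of $\varphi_\mu=\mathbf 1_{\mu+\widehat L^n}$. Its $T$-th coefficient is a product of local Whittaker functions. Up to nonzero constants independent of $T$ and $\mu$, the factor at $\ell$ is $\mathrm{Den}(\ell^{-s};L_\ell,\mu,T)$, and the archimedean factor at $s=0$ is $q^T$ [Ku, BY]. The product rule therefore gives the following.

**Corollary B.** *There is a constant $c_L\neq0$ such that, for all $T>0$ and all $\mu$,*
$$\Big(\sum_p\deg_p\mathcal Z(T,\mu)\log p\Big)q^T=c_L\,E'_T(\tau,0,\varphi_\mu).$$

As $L$ shrinks inside a fixed rational space, the functions $\varphi_\mu$ span all finite-adelic Schwartz functions.

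### 1.2. Previous results and what is new

The formula was conjectured by Kudla; see [Ku] and [BY, Conjecture 1.1]. For nonsingular $T$ that is not positive definite it is purely archimedean. That case was proved at every level by Bruinier–Yang [BY]; see also Garcia–Sankaran [GS]. For $T>0$, the best previous results known to us are the following.

- **Arbitrary dimension.** Li–Zhang [LZ] proved the formula at odd primes where $L$ is self-dual, after the zero-dimensional case in [BY]. X. Li [Li] extended their result to totally real fields. He–Zhang–Zhu [HZZ] treated odd primes where $L$ is almost self-dual.
- **Rank $m\le4$.** Gross–Keating [GK, AR] treated $L=U^2$ at all primes, and Chen–Zhu [CZ] added its singular coefficients. Kudla–Rapoport–Yang [KRY] treated Shimura curves, and Zhu [Zh] treated $\mathcal X_0(N)$ for all $N$. He–Zhu [HZ] treated certain parahoric levels for $m=4$.

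Theorem A is new in two respects.

1. It includes $p=2$ in every dimension. Li–Zhang name this prime as an obstacle to a global formula [LZ, §1.3].
2. It allows arbitrary lattices $L_p$, and hence arbitrarily deep level.

For unimodular $L$, our constant is independent of $p$. It therefore agrees with the constant of [BY, Theorem 1.2] after passing between GSpin and SO. Together with that theorem, Theorem A proves [BY, Conjecture 1.1] in full.

We do not treat singular $T$. For non-maximal $L$, the model $\mathcal M_L$ need not be regular and may depend on $H$; the theorem holds for every choice. The correction terms in [KRY, HZ] concern different models or different divisors.

### 1.3. Method

The key idea comes from Li–Liu [LL, §§2.2, 2.7], which refines the uncertainty-principle method of Li–Zhang. One groups lattices by their intersection $M$ with a fixed subspace. One then proves a Fourier property of each group directly, and inducts on the determinant of $M$.

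In the orthogonal case the resulting functions have singularities. Li–Zhang note that these obstruct a direct extension of the argument [LZ, §1.4]. We get around this by writing each group as an integral of Gaussians (§4.2). The induction is then short, even for $p=2$, where an analogue of the "special" lattices of [LL] appears.

On the geometric side we use global modularity in place of the Bruhat–Tits stratification. Global modularity is also the main tool in [Lu], following W. Zhang's proof of the arithmetic fundamental lemma. The passage from $H$ to $L$ generalizes the rank one reductions of [Zh, HZZ]. It rests on the dimension bound of Proposition 3.3.

## 2. Lattices and densities

In this section, lattices are nondegenerate $\mathbb Z_\ell$-lattices, and $\ell=2$ is allowed. We use Witt's theorem [Kn, §4]: an isometry between primitive sublattices of an integral self-dual lattice extends to the whole lattice.

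**Lemma 2.1.** *Let $B$ be integral of rank $b$, and let $B^-$ be $B$ with the form $-Q$.*

(a) *$B$ embeds primitively in $U^b$ with complement $B^-$, the gluing map being the identity of $B^\vee/B$.*

(b) *If $B\subset U^r$ is primitive and $b\le r$, then $B^\perp$ contains a copy of $U^{r-b}$.*

*Proof.* The lattice $\{(u,v)\in B^\vee\perp(B^-)^\vee:u-v\in B\}$ is integral, self-dual and split. This proves (a). By (a) and Witt's theorem, an isometry of $U^r$ moves $B$ into $U^b$. This proves (b). ∎

Let $\mathrm{mb}$ be the Möbius function on finite abelian groups: $\sum_{C'\subset C}\mathrm{mb}(C')$ is $1$ if $C=0$, and is $0$ otherwise. For a lattice $P$ with moment matrix $T$, write $\mathrm{Den}(H,P)=\mathrm{Den}(H,0,T)$. For a direct summand $M$ of $P$, let $\mathrm{Den}_M(H,P)$ be the volume of the representations that are primitive on $M$.

The following formulas are classical in type; compare [Kit].

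**Lemma 2.2.** *Let $H$ be integral and self-dual. Let $P=M\oplus\langle x_1,\dots,x_a\rangle$, and write $x_i=e_i+w_i$ with $e_i\in M_{\mathbb Q}$ and $w_i\perp M$.*

(a) *With $M'$ running over the lattices in $M_{\mathbb Q}$ that contain $M$,*
$$\mathrm{Den}_M(H,P)=\sum_{M'}\mathrm{mb}(M'/M)\,[M':M]^{\operatorname{rk}P+1-\operatorname{rk}H}\,\mathrm{Den}(H,M'+P).$$

(b) *Suppose $M\subset H$ is primitive with complement $B$. If all $e_i\in M^\vee$, and $\mu_i\in B^\vee/B$ is glued to $e_i$, then*
$$\mathrm{Den}_M(H,P)=\mathrm{Den}_M(H,M)\,\mathrm{Den}(B,\mu,Q(w)).$$
*If some $e_i\notin M^\vee$, then $\mathrm{Den}_M(H,P)=0$.*

*Proof.* (a) Put $d=[M':M]$. The linear maps $M'+P\to H$ have index $d^{\operatorname{rk}H}$ among the linear maps $P\to H$. The integral forms on $M'+P$ have index $d^{\operatorname{rk}P+1}$ among those on $P$. So the representations of $P$ that extend to $M'+P$ have volume $d^{\operatorname{rk}P+1-\operatorname{rk}H}\mathrm{Den}(H,M'+P)$. Now apply Möbius inversion. Only the finitely many integral $M'$ contribute.

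(b) All primitive embeddings of $M$ are conjugate. For each of them, the projection $H\to M^\vee$ is surjective, and its fibre over $e_i$ is $e_i+\mu_i$. Apply Fubini's theorem. ∎

## 3. Special cycles on the smooth model

In §§3–5, $H$ is any even unimodular lattice of signature $(2r-2,2)$ with $r\geq2$. Thus $H=U^2\perp\Gamma$ with $\Gamma$ a sum of copies of $E_8$. We have $r\equiv2\pmod4$, and $H_\ell\cong U^r$ for all $\ell$.

Fix $p$, and put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Fix a neat principal congruence subgroup $K\subset K_H^p$. Let $\mathcal M_K$ be the corresponding cover of $\mathcal M_W$. It is a smooth scheme of relative dimension $2r-2$, finite over a Siegel moduli scheme. For a positive definite $\mathbb Z$-lattice $P$, let $\mathcal Z(P)\to\mathcal M_K$ classify isometric embeddings $P\to V(A)$.

### 3.1. Results used

Facts (F1)–(F5) are standard and hold for all $p$. See [KM], [AGHM, §4], [HM1, §6] and [HM2, §2].

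**(F1)** The group $\mathrm{GSpin}(H)(\mathbb A_f^p)$ acts on the finite étale tower of prime-to-$p$ level covers. The action lifts to prime-to-$p$ quasi-isogenies of $A$ that respect $V(A)_{\mathbb Q}$.

**(F2)** At a geometric point $y$, the lattice $V(A_y)$ is positive definite, integral, and saturated in $\mathrm{End}(A_y)$. It consists of the endomorphisms whose realizations lie in the realizations of $H\subset\mathrm{End}(C(H))$. Over a connected base, being special can be checked at one point.

**(F3)** At a geometric point $y$ of characteristic $p$, the crystalline realization $D$ of $H$ is an integral self-dual lattice over the Witt vectors. The space $D[1/p]$ carries a Frobenius-linear isometry $\phi$, with the following properties:

- $V(A_y)\otimes\mathbb Z_p$ is saturated in $D^{\phi=1}$;
- $D\cap\phi^{-1}D$ is the preimage of $(\mathrm{Fil}^1)^\perp$, where $\mathrm{Fil}^1\subset D/pD$ is the isotropic Hodge line;
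- $A_y$ is supersingular exactly when all slopes of $D$ are zero.

**(F4)** The map $\mathcal Z(P)\to\mathcal M_K$ is finite and unramified. For $P$ of rank one it is étale locally an effective Cartier divisor, whose conormal bundle is the tautological bundle $\omega$. The tangent space of the special fibre of $\mathcal Z(P)$ at a geometric point is
$$\mathrm{Hom}\big(\mathrm{Fil}^1,(\mathrm{Fil}^1+\overline P)^\perp/\mathrm{Fil}^1\big),$$
where $\overline P$ is the span of $P$ in $D/pD$.

**(F5)** The generic fibre of $\mathcal Z(P)$ is smooth of codimension $\operatorname{rk}P$, or empty. Each of its geometric points determines an $\mathrm{SO}(\widehat H)$-orbit of embeddings $P\to\widehat H$, in a locally constant way. For $P=\Lambda$, complex uniformization identifies the locus of the orbit of the inclusion with $\mathrm{Sh}_L$, pulled back to level $K$.

**(F6)** *Modularity* ([HM1]; [HM2, Theorem F] with $d=1$, applied to the lattices $NH$ with $p\nmid N$). Let $\varphi$ be a Schwartz function on $H\otimes\mathbb A_f^p$, and take a sufficiently small prime-to-$p$ level. For $t>0$, let $\mathcal Z(t,\varphi)$ be the divisor of those $x\in V(A)\otimes\mathbb Z_{(p)}$ with $Q(x)=t$, weighted by $\varphi$. Put $\mathcal Z(0,\varphi)=-\varphi(0)c_1(\omega)$. For every linear functional $\lambda$ on $\mathrm{Pic}\otimes\mathbb C$, the series $\Theta_\varphi=\sum_t\lambda(\mathcal Z(t,\varphi))q^t$ is modular of weight $r$ for the Weil representation. Since the signature of $H$ is divisible by $8$, this gives
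$$\Theta_\varphi(-1/\tau)=\tau^r\,\Theta_{\widehat\varphi}(\tau).$$

**(F7)** *The Gross–Keating formula.* The cycle $\mathcal Z(\Gamma)$ is smooth. It is the canonical model for $U^2$, pulled back to level $K$ [AGHM, §4.4]. That model is the stack of pairs of elliptic curves $(E_1,E_2)$, and the special endomorphisms orthogonal to $\Gamma$ form $\mathrm{Hom}(E_1,E_2)$. For a positive definite ternary lattice $P_1$ and every $p$,
$$\deg_p\mathcal Z(\Gamma\perp P_1)=-\frac{\mathrm{Den}'(U^2_p,P_1)}{\nu_p(U^2)}\prod_{\ell\ne p}\frac{\mathrm{Den}(U^2_\ell,P_1)}{\nu_\ell(U^2)},\qquad \nu_\ell(U^2)=(1-\ell^{-2})^2.$$
See [GK, AR], and [CZ] for the normalization on the stack.

### 3.2. Intersection classes

Write $G_0$ for the Grothendieck group of coherent sheaves. Suppose $P=M\oplus\langle x_1,\dots,x_a\rangle$. Derived tensor product with the structure sheaves of the divisors of the $x_i$ gives a map
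$$i^!:G_0(\mathcal Z(M))\to G_0(\mathcal Z(P)).$$
Taking $M=0$ gives a class $[P]=i^![\mathcal O]$.

For an integral $W$-scheme $Y$ of finite type, put $d(Y)=\dim Y$ if $Y$ lies over $k$, and $d(Y)=1+\dim Y[1/p]$ otherwise. Let $F_dG_0$ be generated by the classes $[\mathcal O_Y]$ with $d(Y)\le d$. The kernel and cokernel of an endomorphism of a module of finite length have equal length. Applying this at generic points, one divisor at a time, gives
$$i^!F_d\subset F_{d-a}.\tag{3.1}$$

**Lemma 3.1** (cf. [Ho]). *The class $[P]$ does not depend on the basis of $P$.*

*Proof.* Permutations and sign changes are harmless. So it suffices to compare $(x_1,x_2)$ with $(x_1,x_1+x_2)$. Let $J$ be the ideal of $\mathcal Z(\langle x_1,x_2\rangle)$ on the divisor of $x_1$. By (F4), the two homology sheaves are $\mathcal O/J$ and $\mathrm{Ann}(J)\otimes\omega$ for either basis. ∎

If $M'\supset M$ has finite index, then $\mathcal Z(M')$ is closed in $\mathcal Z(M)$. We regard $[M']$ as a class on $\mathcal Z(M)$, so that $i^![M']=[M'+P]$.

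### 3.3. The supersingular locus

Let $\zeta\in C(H_{\mathbb Q})$ be the product of an orthogonal basis. It commutes with GSpin, so it defines a quasi-endomorphism of $A$. In each realization, it is a multiple of the product of any orthogonal basis.

**Lemma 3.2.** *The étale sheaf $V(A)_{\mathbb Q}$ is locally constant on the reduced supersingular locus. Let $S$ be the open and closed part where its rank is $2r$. Then $S$ is proper, and it contains every point $y$ of the special fibre with $\operatorname{rk}V(A_y)\ge2r-1$.*

*Proof.* Let $R$ be a strict henselization of the supersingular locus at a point $y$. An endomorphism of $A_y$ extends over a largest closed subscheme of $\operatorname{Spec}R$, because the endomorphism scheme is a disjoint union of finite unramified schemes.

Specialization of $\mathrm{End}^0$ from any geometric generic point of $\operatorname{Spec}R$ is injective. It is bijective, since both algebras have dimension $4(\dim A)^2$. So a multiple of each endomorphism of $A_y$ extends over the reduced ring $R$. Hence $\mathrm{End}^0(A)$ is locally constant, and by (F2) so is $V(A)_{\mathbb Q}$.

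Properness follows from Oort's theorem that the Siegel supersingular locus is proper.

Suppose $x_1,\dots,x_{2r-1}\in V(A_y)$ are nonzero and orthogonal. The slopes of $D$ are symmetric about zero, so they all vanish, and $A_y$ is supersingular. Moreover, $x_{2r-1}\cdots x_1\zeta$ is special in every realization, and it is nonzero and orthogonal to the $x_i$. ∎

Put $V'=\mathbb B\perp\Gamma_{\mathbb Q}$, where $\mathbb B$ is the quaternion algebra ramified at $p$ and $\infty$, with its norm form. By Hasse–Minkowski, $V'$ is the unique positive definite space isometric to $H_{\mathbb Q_\ell}$ for all $\ell\ne p$. Thus $V(A_y)_{\mathbb Q}\cong V'$ for $y\in S$. The space $V'_p$ has trivial discriminant and is not split.

**Proposition 3.3.** *Let $P$ be positive definite. Let $Y\subset\mathcal Z(P)_k$ be an integral closed subscheme whose image meets $S$.*

(a) *If $Y$ does not map into $S$, then $\dim Y\le2r-2-\operatorname{rk}P$.*

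(b) *If $Y$ maps into $S$ and $P_p$ contains $U^{r-m}$, then $\dim Y\le m-2$.*

*Proof.* Let $y$ be a geometric generic point of $Y$, and put $N=V(A_y)\supset P$. The point $y$ lifts to $\mathcal Z(N)$, which is finite over $\mathcal M_K$. By (F4),
$$\dim Y\le\dim(\mathrm{Fil}^1+\overline N)^\perp-1.\tag{3.2}$$
Let $N_W\subset D$ be the span of $N$ over the Witt vectors. By (F3), $(D+\phi D)/D$ has length one.

(a) Here $A_y$ is not supersingular, since $S$ is open and closed in the supersingular locus. So $D$ has a negative slope.

Put $D'=D\cap N_W[1/p]$. If $\phi D'\not\subset D$, then $D+\phi D'=D+\phi D$. In that case $\phi$ preserves the image of $D$ in $D[1/p]/N_W[1/p]$, so all slopes are nonnegative. This is a contradiction. Hence $\phi D'=D'$, and $D'$ is spanned by its invariants. Saturation gives $D'=N_W$, so $\dim\overline N=\operatorname{rk}N$.

If $\mathrm{Fil}^1\subset\overline N$, then $\phi$ preserves $D\cap N^\perp$ by (F3). Again all slopes would be nonnegative. So $\mathrm{Fil}^1\not\subset\overline N$, and (3.2) gives (a).

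(b) We use a standard lattice-chain argument (cf. [HP]), which also works for $p=2$. Put $D_j=D+\phi D+\dots+\phi^jD\subset N_W^\vee$. Let $d\geq1$ be least such that $\phi D_d=D_d$. Each step of $D_0\subset\dots\subset D_d$ has length one. The dual of $D_d$ is the largest $\phi$-stable sublattice of $D$, namely $N_W$. Thus $D/N_W$ has length $d$, and $N_p^\vee/N_p$ has length $2d$. By (3.2), $\dim Y\le d-1$.

For $1\le j<d$, the lattices $D_j$ and $\phi D_j$ are distinct, and each contains $\phi D_{j-1}$ with colength one. So their intersection is $\phi D_{j-1}$. Consequently, a $\phi$-stable lattice contained in $D_j$ is contained in $D_{j-1}$. Applying this repeatedly to $pD_d\subset D_{d-1}$ gives $pN_p^\vee\subset N_p$. Since $D_d$ is a sum of integral lattices, we also get $Q(N_p^\vee)\subset p^{-1}\mathbb Z_p$.

Write $N_p=U^{r-m}\perp N'$, with $N'$ of rank $2m$. Then $2d\le2m$. If equality held, we would have $N'=pN'^\vee$. Then $(N',Q/p)$ would be integral and self-dual with trivial discriminant, hence split. But $V'_p$ is not split. So $d\le m-1$. ∎

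### 3.4. Local intersection numbers

Fix a product $\zeta'$ of an orthogonal basis of $V'$ with $\zeta'^2=\zeta^2$. Call an isometry *oriented* if it carries $\zeta'$ to $\zeta$. Identify $V'\otimes\mathbb A_f^p$ with $H\otimes\mathbb A_f^p$ by an oriented isometry. A bar denotes the image of a subgroup in SO.

By Lemma 3.2, the oriented isometries $\rho:V'\to V(A)_{\mathbb Q}$ form a locally constant sheaf on $S$. This sheaf defines an étale formal scheme over the completion of $\mathcal M_K$ along $S$. If $\eta$ is the level structure, then $h=\rho^{-1}\eta$ is a locally constant function on it, with values in $\mathrm{SO}(V')(\mathbb A_f^p)/\overline K$. Let $\mathcal N_h$ be its fibres, and put $\mathcal N=\mathcal N_1$.

For $0\ne x\in V'$, let $\mathcal N_h(x)$ be the locus where $\rho(x)\in V(A)\otimes\mathbb Z_{(p)}$. By (F4), it is a Cartier divisor with conormal bundle $\omega$. For a lattice $P\subset V'$, let $\mathcal N_h(P)$ be the intersection of these divisors over a basis of $P$.

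Suppose $K'\subset K$ is open and has the same intersection with the centre. Then $K/K'=\overline K/\overline{K'}$, so $K'$ gives the same $\mathcal N$. Apply this to $K'=K\cap gKg^{-1}$, where $g$ lifts $h$. By (F1), we find:

$(\ast)$ *The Hecke correspondence of $g$ induces an isomorphism $\mathcal N\cong\mathcal N_h$ that respects all special divisors.*

Put $\kappa=[\overline{K_H^p}:\overline K]/[K_H^p:K]$. For a $\mathbb Z_{(p)}$-lattice $P\subset V'$ with basis $x_1,\dots,x_{2r-1}$, define
$$\mathrm{Int}(P)=\kappa\,\chi\big(\mathcal N,\mathcal O_{\mathcal N(x_1)}\otimes^{\mathbb L}\dots\otimes^{\mathbb L}\mathcal O_{\mathcal N(x_{2r-1})}\big),\qquad \partial\mathrm{Den}(P)=-\frac{\mathrm{Den}'(H_p,P)}{\nu_p(H)}.$$
We have $\mathrm{Den}(H_p,P)=0$, because a quadratic space is determined by its discriminant and a nondegenerate hyperplane.

**Lemma 3.4.** *$\mathrm{Int}(P)$ is finite and independent of the basis. For a $\mathbb Z$-lattice $P\subset V'$ of rank $2r-1$,*
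$$\deg_p\mathcal Z(P):=\frac{\chi([P])}{[K_H^p:K]}=\mathrm{Int}(P_{(p)})\prod_{\ell\ne p}\frac{\mathrm{Den}(H_\ell,P)}{\nu_\ell(H)}.$$

*Proof.* By (F5) and Lemma 3.2, $\mathcal Z(P)$ is supported over $S$ and is proper. An embedding $P\to V(A_y)$ extends uniquely to an oriented isometry $\rho$. Hence
$$\mathcal Z(P)=\coprod_{h:\ h^{-1}P\subset\widehat H^p}\mathcal N_h(P).\tag{3.3}$$
Scaling $P$ by an integer prime to $p$ makes $h=1$ occur, which proves finiteness. Independence of the basis follows from Lemma 3.1, since $\mathcal N(x)$ is unchanged when $x$ is scaled by $\mathbb Z_{(p)}^\times$.

By $(\ast)$, all terms of (3.3) contribute equally. By the local Siegel–Weil formula, their number is $[\overline{K_H^p}:\overline K]$ times the stated product. ∎

**Lemma 3.5.** *If $P_p$ contains $U^{r-2}$, then $\mathrm{Int}(P)=\partial\mathrm{Den}(P)$.*

*Proof.* The space $P_{\mathbb Q}$ represents $\Gamma_{\mathbb Q}$ by Hasse–Minkowski, since both are positive definite and the codimension is three. We have $\Gamma_p\cong U^{r-2}$. By weak approximation for $\mathrm{SO}(P_{\mathbb Q})$, we may arrange that $\Gamma\subset P$.

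Then $P=(\Gamma\perp P_1)_{(p)}$ for a ternary $\mathbb Z$-lattice $P_1$. After scaling $P_1$ by an integer prime to $p$, it is represented by $U^2_\ell$ for all $\ell\ne p$. Lemma 2.2(b) gives
$$\mathrm{Den}(X;H_\ell,\Gamma\perp P_1)=\mathrm{Den}(X;H_\ell,\Gamma)\,\mathrm{Den}(X;U_\ell^2,P_1).$$

A sublattice $U^{r-1}\perp\langle1\rangle$ of $H_{\mathbb Q_\ell}$ lies in exactly one integral self-dual lattice. So $\nu_\ell(H)=\mathrm{Den}(H_\ell,U^{r-1}\perp\langle1\rangle)$. Lemma 2.2(b) then gives $\nu_\ell(H)=\mathrm{Den}(H_\ell,\Gamma)\,\nu_\ell(U^2)$.

Now compare Lemma 3.4 with (F7), and cancel the nonzero product over $\ell\ne p$. ∎

## 4. Two Fourier identities

Fix an additive character $\psi$ of $\mathbb Q_p$ with kernel $\mathbb Z_p$. Fourier transforms on $V'_p$ use $\psi((x,y))$ and the self-dual measure.

In this section, $M\subset V'$ is an integral $\mathbb Z_{(p)}$-lattice of rank $2r-2$ such that **$M_p$ has no primitive embedding in $H_p$**. Let $\Pi\subset V'_p$ be the plane orthogonal to $M$. Write $x\in V'_p$ as $x=e+w$, with $e\in M\otimes\mathbb Q_p$ and $w\in\Pi$.

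Call a function *admissible* if it is defined and locally constant where $Q(w)\ne0$, and is bounded by a constant multiple of
$$\beta(x)=1+\max(0,\operatorname{val}Q(w)).$$
The function $\beta$ is locally integrable, whether $\Pi$ is split or anisotropic. So admissible functions define distributions on $V'_p$.

### 4.1. The geometric side

Let $C\to\mathcal N$ be a morphism from a smooth projective connected curve over $k$. For $0\ne x\in V'$, put $f_C(x)=\deg\mathcal O(\mathcal N(x))|_C$. Put $f_C(0)=-\deg\omega|_C$.

**Lemma 4.1.** *$f_C$ extends to a Schwartz function on $V'_p$, and $\widehat f_C=-f_C$.*

*Proof.* The set $N=\rho^{-1}(V(A_C)\otimes\mathbb Z_{(p)})$ is a lattice of full rank in $V'$. On $N$ we have $f_C=-\deg\omega|_C$. For $x\notin N$, the value $f_C(x)$ is the length of $C\times_{\mathcal N}\mathcal N(x)$. This scheme depends only on $x+N$, and it is empty unless $x\in N^\vee$. This proves the first claim.

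For a Schwartz function $\Phi$ on $V'\otimes\mathbb A_f$, put $\theta_\Phi=\sum_{x\in V'}\Phi(x)q^{Q(x)}$. Since $r\equiv2\pmod4$, Poisson summation gives
$$\theta_\Phi(-1/\tau)=(\tau/i)^r\theta_{\widehat\Phi}(\tau)=-\tau^r\theta_{\widehat\Phi}(\tau).$$

Let $\varphi$ be as in (F6). We can shrink $K$ as far as $\varphi$ requires without changing $\mathcal N$. The pullback of $\mathcal Z(t,\varphi)$ to $\mathcal N$ is $\sum_{Q(x)=t}\varphi(x)\mathcal N(x)$. Taking $\lambda$ to be the degree on $C$, we get $\Theta_\varphi=\theta_{f_C\otimes\varphi}$.

Comparing the two transformation laws shows that $\theta_{(f_C+\widehat f_C)\otimes\varphi}=0$ for every $\varphi$. Each coefficient is a finite sum, and a suitable $\varphi$ isolates any given $x\in V'$. So $f_C+\widehat f_C$ vanishes on the dense subset $V'$. ∎

**Proposition 4.2.** *The function*
$$F_M(x)=\sum_{M'\supset M}\mathrm{mb}(M'/M)\,\mathrm{Int}(M'+\langle x\rangle),\qquad x\in V'\setminus M_{\mathbb Q},$$
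*extends to an admissible function, and $\widehat F_M=-F_M$.*

*Proof.* Choose a $\mathbb Z$-form of $M$ contained in $\widehat H^p$, and use it to define $\mathcal Z(M)$. The $M'$ correspond to its overlattices of $p$-power index. By (3.1), the class $\xi=\sum\mathrm{mb}(M'/M)[M']$ lies in $F_1G_0(\mathcal Z(M))$.

By (F5), the generic fibre of $\mathcal Z(M)$ is finite and reduced. The restriction of $\xi$ to it is the structure sheaf of the locus where $M_p\to H_p$ is primitive. That locus is empty by hypothesis. So $\xi$ is a combination of points and integral curves in the special fibre.

Let $\pi:\mathcal N(M)\to\mathcal Z(M)$ be the natural map. It is étale over the completion along $S$, and
$$F_M(x)=\kappa\,\chi\big(\pi^*\xi\otimes^{\mathbb L}\mathcal O_{\mathcal N(x)}\big).$$
Points contribute zero, and so do curves whose image misses $S$. By Proposition 3.3(a), each remaining curve $Y$ maps into $S$, so it is proper.

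Choose a finite cover $C\to Y$ by a smooth connected curve over which all endomorphisms of the geometric generic fibre of $A$ are defined. Modulo points, $[\mathcal O_Y]$ is a rational multiple of the pushforward of $[\mathcal O_C]$. The pullback of $\pi$ to $C$ is a disjoint union of copies of $C$. If it is nonempty, the copies are permuted simply transitively by
$$\Omega=\{\gamma\in\mathrm{SO}(V')(\mathbb Q)\cap\overline K:\ \gamma|_M=1\}.$$
Thus there are finitely many curves $C_i\to\mathcal N$ and rational numbers $a_i$ such that
$$F_M(x)=\sum_i a_i\sum_{\gamma\in\Omega}f_{C_i}(\gamma x).$$

The group $\Omega$ is discrete in $\mathrm{SO}(\Pi)$, because $V'$ is definite. If $\Pi$ is anisotropic, then $\Omega$ is finite. Otherwise $Q(u,v)=uv$ on $\Pi$, and $\mathrm{SO}(\Pi)=\mathbb Q_p^\times$ acts by $(u,v)\mapsto(tu,t^{-1}v)$. In both cases, the number of $\gamma$ that move $w$ into a fixed compact set is $O(\beta(x))$, and the sum is locally finite where $Q(w)\neq0$.

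So the sum is admissible. It converges as a distribution by dominated convergence. Now apply Lemma 4.1 to each term. ∎

### 4.2. The analytic side

**Proposition 4.3.** *The function*
$$G_M(x)=\sum_{M'\supset M}\mathrm{mb}(M'/M)\,\partial\mathrm{Den}(M'_p+\mathbb Z_px)$$
*is admissible, and $\widehat G_M=-G_M$.*

*Proof.* Local constancy is clear, since the isometry class of $M'_p+\mathbb Z_px$ is locally constant. For the rest of the proof, write $M$ for $M_p$.

By Lemma 2.2(a), there is a polynomial $c(X)$ with $c(p^{-j})=\mathrm{Den}_M(U^{r+j},M)$ for all $j\ge0$. By hypothesis, $c(1)=0$.

Put $\|b\|=\max(1,|b|)$. With $dy$ the probability measure on $M$, define
$$g_b(x)=\mathbf 1_{M^\vee}(e)\int_M\psi(-bQ(x+y))\,dy.$$
For $j\ge r-2$, Lemma 2.1(a) embeds $M$ primitively in $U^{r+j}$ with complement $M^-\perp U^{j+2-r}$. Also $\int_{\mathbb Z_p^2}\psi(buv)\,du\,dv=\|b\|^{-1}$. So Lemma 2.2 and Fourier inversion on $\mathbb Q_p$ give, at $X=p^{-j}$,
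$$\sum_{M'}\mathrm{mb}(M'/M)X^{2\,\mathrm{length}(M'/M)}\mathrm{Den}(X;H_p,M'+\mathbb Z_px)=c(X)\,\alpha(X;x),\tag{4.1}$$
where
$$\alpha(X;x)=\lim_{N\to\infty}\int_{p^{-N}\le|b|\le p^N}\|b\|^{r-2}X^{\log_p\|b\|}\,g_b(x)\,db.$$

*Convergence.* On a quadratic space of dimension $2a$, Weil's formula says that the Fourier transform of $\psi(-bQ)$ is $\gamma(-bQ)|b|^{-a}\psi(Q/b)$, where $\gamma$ is the Weil index. Apply this on $M\otimes\mathbb Q_p$. Once $|b|$ is so large that $\psi(Q/b)=1$ on $M^\vee$, we obtain
$$\|b\|^{r-2}g_b(x)=\mathrm{vol}(M)^{-1}\,\mathbf 1_M(e)\,\gamma(-bQ|_M)\,|b|^{-1}\psi(-bQ(w)).$$
So the integral over each shell $|b|=p^i$ is bounded independently of $i$ and $x$.

The Weil index is unchanged when $b$ is multiplied by an element of $1+p^3\mathbb Z_p$, since these elements are squares. Hence the integral over such a large shell vanishes if $i>\operatorname{val}Q(w)+3$. Therefore $\alpha(X;x)$ is a polynomial in $X$. Moreover, the truncated integrals $\alpha_N(x)$ at $X=1$ are $O(\beta(x))$, uniformly in $N$.

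Thus (4.1) is an identity of polynomials. Every density on its left side vanishes at $X=1$, and so does $c$. Differentiating at $X=1$ gives
$$G_M(x)=-\nu_p(H)^{-1}c'(1)\,\alpha(1;x).$$
In particular, $G_M$ is admissible.

*Fourier transform.* For every $b\ne0$, the form $bQ$ on $V'_p$ is the sum of a split form and the anisotropic quaternary form. So its Weil index is $-1$. Averaging over $M$ and multiplying by $\mathbf 1_{M^\vee}(e)$ are commuting operators, and the Fourier transform exchanges them. Hence
$$\widehat g_b=-|b|^{-r}g_{-1/b}.$$
The substitution $b'=-1/b$ preserves the range $p^{-N}\le|b|\le p^N$, and
$$\|b\|^{r-2}|b|^{-r}\,db=\|b'\|^{r-2}\,db'.$$
So $\widehat\alpha_N=-\alpha_N$ for every $N$. Dominated convergence finishes the proof. ∎

## 5. The unimodular case at every prime

**Theorem 5.1.** *For every prime $p$ and every $\mathbb Z_{(p)}$-lattice $P\subset V'$ of rank $2r-1$, we have $\mathrm{Int}(P)=\partial\mathrm{Den}(P)$.*

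*Proof.* Put $\Delta=\mathrm{Int}-\partial\mathrm{Den}$. It vanishes on non-integral lattices. With $P'$ running over lattices in $P_{\mathbb Q}$, define
$$\delta(P)=\sum_{P'\supset P}\mathrm{mb}(P'/P)\,\Delta(P'),\qquad\text{so that}\qquad\Delta(P)=\sum_{P'\supset P}\delta(P').$$
By Lemma 3.5, $\delta(P)=0$ whenever $P_p$ contains $U^{r-2}$. We must show that $\delta=0$.

Suppose not. Consider pairs $(P,M)$ in which $\delta(P)\ne0$ and $M$ is a direct summand of $P$ of corank one. Choose a pair that minimizes $\operatorname{val}\det M$, where $\det$ is the determinant of the bilinear form. For this $M$, choose $P$ maximal under inclusion. Both choices are possible because $P$ is integral.

The lattice $M_p$ does not contain $U^{r-2}$. It therefore has no primitive embedding in $H_p$: otherwise Lemma 2.1(b) would apply to its complement, which has rank two. So §4 applies. The function $\Phi=F_M-G_M$ is admissible, and $\widehat\Phi=-\Phi$.

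For rational $x\notin M_{\mathbb Q}$, Möbius inversion gives
$$\Phi(x)=\sum_{P'\ni x,\ P'\cap M_{\mathbb Q}=M}\delta(P').\tag{5.1}$$
If $P=M+\langle x\rangle$, then $\Phi(x)=\delta(P)$ by maximality. Thus $\Phi\ne0$.

*Step 1: the support of $\Phi$.* Let $P'=M+\langle e+w\rangle$ satisfy $\delta(P')\ne0$. Since $P'$ is integral, $e\in M^\vee$. Put $z=w/(2Q(w))$. Then $Q(z)=1/(4Q(w))$, and
$$P'^\vee=\{v+cz:\ v\in M^\vee,\ c+(v,e)\in\mathbb Z_{(p)}\}.$$

For primitive $z'\in P'^\vee$, the summand $P'\cap z'^\perp$ has determinant $(z',z')\det P'$, up to a unit. The vector $z$ gives the summand $M$. By minimality, $z$ therefore minimizes $\operatorname{val}Q$ on $P'^\vee$. In other words,
$$4Q(w)Q(v)+c^2\in\mathbb Z_{(p)}\quad\text{whenever } v\in M^\vee \text{ and } c+(v,e)\in\mathbb Z_{(p)}.\tag{5.2}$$

Comparing $c$ with $c+1$ gives $2c\in\mathbb Z_{(p)}$, so $2e\in M$. If $p$ is odd, then $e\in M$.

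Suppose $p=2$ and $e\notin M$. For $v\in M^\vee$, (5.2) gives
$$\operatorname{val}Q(v)\ge-\operatorname{val}(16Q(w)),\quad\text{with equality exactly when }(v,e)\notin\mathbb Z_{(2)}.\tag{5.3}$$
So $(v,e)$ is non-integral exactly where $\operatorname{val}Q$ attains its minimum on $M^\vee$. The class $e+M$ is therefore determined by $M$.

Put $\widetilde M=M+\langle e\rangle$ if such a $P'$ with $e\notin M$ exists, and put $\widetilde M=M$ otherwise. By (5.1) and the density of rational points, $\Phi$ is supported on $\widetilde M_p\oplus\Pi$.

*Step 2: uncertainty.* By Step 1, $\Phi=-\widehat\Phi$ is invariant under translation by $\widetilde M_p^\vee$. It is also nonzero and supported on $\widetilde M_p\oplus\Pi$. Hence
$$\widetilde M^\vee\subset\widetilde M.$$
If $\widetilde M=M$, then $M_p$ is self-dual of rank $2r-2$. It then contains $U^{r-2}$, a contradiction.

*Step 3: the remaining dyadic case.* Now $p=2$ and $[\widetilde M:M]=2$. The chain $M\subset\widetilde M^\vee\subset\widetilde M\subset M^\vee$ gives $[M^\vee:M]\le4$. The alternating form on $M/2M$ has a radical of even dimension, and this radical contains the nonzero class of $2e$. So $M^\vee/M\cong(\mathbb Z/2)^2$.

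In particular, $Q(M^\vee)\subset\frac14\mathbb Z_{(2)}$. The equality case of (5.3) then gives $\operatorname{val}Q(w)\le-2$. Both $Q(e)+Q(w)$ and $Q(2e)$ are integral, so $Q(2e)$ is a unit.

It follows that $M_p=M_0\perp M_1$, where $M_0$ is self-dual of rank $2r-4$ and $M_1$ represents a unit $u$. Either $M_0\cong U^{r-2}$, or $M_0\cong U^{r-3}\perp N$ with $N$ the unramified norm form. In the second case $N$ represents $-u$. So $N\perp\langle u\rangle$ has an isotropic vector that pairs to a unit with a vector of $N$, and it therefore contains $U$. In both cases $M_p$ contains $U^{r-2}$, a contradiction. ∎

**Corollary 5.2.** *For every positive definite $\mathbb Z$-lattice $P$ of rank $2r-1$,*
$$\deg_p\mathcal Z(P)=-\frac{\mathrm{Den}'(H_p,P)}{\nu_p(H)}\prod_{\ell\ne p}\frac{\mathrm{Den}(H_\ell,P)}{\nu_\ell(H)}.$$

*Proof.* If $H_{\mathbb Q_\ell}$ fails to represent $P$ for some $\ell\ne p$, then both sides vanish. Otherwise, add a line to $P_{\mathbb Q}$ to make the discriminant trivial. The result is positive definite and isometric to $H_{\mathbb Q_\ell}$ for all $\ell\neq p$, so it is $V'$. Now apply Lemma 3.4 and Theorem 5.1. ∎

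## 6. Arbitrary level: proof of Theorem A

Return to $L\subset H$ with $r\ge m$. Let $x_1,\dots,x_n$ be a basis of an abstract quadratic space with moment matrix $T$. In its orthogonal sum with $\Lambda_{\mathbb Q}$, form the lattice
$$P=\Lambda\oplus\langle x_1+\tilde\mu_1,\dots,x_n+\tilde\mu_n\rangle.$$
It has rank $2r-1$, and at level $K$ we have $\mathcal Z(T,\mu)=\mathcal M_L\times_{\mathcal Z(\Lambda)}\mathcal Z(P)$.

If $L_{\mathbb Q_\ell}$ fails to represent $T$ for some $\ell\ne p$, then $H_{\mathbb Q_\ell}$ fails to represent $P$ by Witt cancellation. Both sides of Theorem A then vanish. So we may assume $P\subset V'$. In this case $\mathrm{Den}(L_p,\mu,T)=0$.

For $\xi\in G_0(\mathcal Z(\Lambda))$, put
$$I(\xi)=\chi(\mathcal Z(P),i^!\xi)/[K_H^p:K].$$

**Step 1. $I(\xi)$ depends only on the restriction of $\xi$ to the generic fibre.**

By the localization sequence for $G_0$, it suffices to show that $I(\mathcal O_Y)=0$ for integral $Y\subset\mathcal Z(\Lambda)_k$. This is clear if the image of $Y$ misses $S$.

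Otherwise, note that $\operatorname{rk}\Lambda=2r-m$, and that $\Lambda_p\supset U^{r-m}$ by Lemma 2.1(b). Both cases of Proposition 3.3 therefore give $\dim Y\le m-2=n-1$. By (3.1), $i^![\mathcal O_Y]\in F_{-1}=0$.

We may thus write $I(Z)$ for an open and closed part $Z$ of the generic fibre. The map $\mathcal M_L\to\mathcal Z(\Lambda)$ is finite, so the projection formula and (F5) give
$$\deg_p\mathcal Z(T,\mu)=I(\mathrm{Sh}_L).\tag{6.1}$$

**Step 2. The primitive locus.**

Let $Z^\circ$ be the part of the generic fibre where $\Lambda\to\widehat H$ is primitive. Its structure sheaf is the restriction of $\sum\mathrm{mb}(\Lambda'/\Lambda)[\Lambda']$, where $\Lambda'$ runs over all overlattices of finite index. Hence
$$I(Z^\circ)=\sum_{\Lambda'}\mathrm{mb}(\Lambda'/\Lambda)\,\deg_p\mathcal Z(\Lambda'+P).$$
Insert Corollary 5.2. The sum factors over the primes, and Lemma 2.2 evaluates each factor. At $p$, we apply that lemma to $H_p\perp U^j$ for all $j$ and differentiate at $X=1$, where the densities of $\Lambda'+P$ and of $T$ vanish. The result is
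$$I(Z^\circ)=-\Big(\prod_\ell\frac{\mathrm{Den}_\Lambda(H_\ell,\Lambda)}{\nu_\ell(H)}\Big)\,\mathrm{Den}'(L_p,\mu,T)\prod_{\ell\ne p}\mathrm{Den}(L_\ell,\mu,T).\tag{6.2}$$

**Step 3. All pieces of $Z^\circ$ contribute equally.**

Let $\Sigma_\ell$ be the set of $\mathrm{SO}(H_\ell)$-orbits of primitive embeddings $\Lambda\to H_\ell$. By Witt's theorem, $\mathrm O(H_\ell)$ acts transitively on $\Sigma_\ell$, so $|\Sigma_\ell|\le2$. We have $|\Sigma_\ell|=1$ whenever $L_\ell$ represents a unit, and so for almost all $\ell$.

By (F5), $Z^\circ$ is the disjoint union of pieces $Z_\varepsilon$ indexed by $\varepsilon\in\Sigma=\prod_\ell\Sigma_\ell$. One of them is $\mathrm{Sh}_L$.

First fix $\varepsilon_p$. Let $\mathcal Y\subset\mathcal Z(\Lambda)$ be the closure of the part of the generic fibre whose orbit at $p$ is $\varepsilon_p$. The orbits away from $p$ are locally constant on all of $\mathcal Z(\Lambda)$. So (3.3) gives
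$$[K_H^p:K]\,I(Z_\varepsilon)=\sum_h\chi(\mathcal N_h(P),i^!\mathcal O_{\mathcal Y}).$$
The sum is over those $h$ for which $h^{-1}P\subset\widehat H^p$ and $h^{-1}|_\Lambda$ lies in $\varepsilon_\ell$ for every $\ell\ne p$.

Prime-to-$p$ Hecke correspondences are étale and preserve the $p$-adic realization on the generic fibre. So the isomorphisms $(\ast)$ respect $\mathcal Y$, and all terms of the sum are equal.

By the local Siegel–Weil formula, the number of terms is $[\overline{K_H^p}:\overline K]$ times a product of local counts. The count at $\ell$ is $\nu_\ell(H)^{-1}$ times the volume of the representations $P\to H_\ell$ whose restriction to $\Lambda$ lies in $\varepsilon_\ell$. Volumes are invariant under $\mathrm O(H_\ell)$, so this count equals
$$\frac{\mathrm{Den}_\Lambda(H_\ell,P)}{|\Sigma_\ell|\,\nu_\ell(H)}.\tag{6.3}$$
Hence $I(Z_\varepsilon)$ depends only on $\varepsilon_p$.

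Next choose $v\in H$ with $Q(v)=1$. Conjugation by $v$ in $C(H)$ acts on $H$ by an isometry $\sigma$ of determinant $-1$. It preserves the Shimura datum and the level, so it induces an automorphism of the canonical model $\mathcal M_K$. Left multiplication by $v$ lifts this automorphism to $A$, compatibly with special endomorphisms. It therefore acts on $\mathcal Z(\Lambda)$ and $\mathcal Z(P)$, preserves $I$, and carries $Z_\varepsilon$ to $Z_{\sigma\varepsilon}$.

Since $\Sigma_p=\{\varepsilon_p,\sigma\varepsilon_p\}$, all the numbers $I(Z_\varepsilon)$ are equal. Thus
$$I(\mathrm{Sh}_L)=I(Z^\circ)/|\Sigma|.\tag{6.4}$$

**Step 4. The constant.**

The count (6.3) is purely local. It is valid at every prime $\ell$, including $p$, and for any $x\in L_{\mathbb Q_\ell}^n$ with nonsingular moment matrix $T$. Apply it to the orbit of the inclusion $\Lambda\subset H_\ell$. The stabilizer of this inclusion in $\mathrm{SO}(H_\ell)$ is $\overline K_{L,\ell}$. So the count also equals
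$$\#\{h\in\mathrm{SO}(L_{\mathbb Q_\ell})/\overline K_{L,\ell}:\ h^{-1}x\in\mu+L_\ell^n\}=\frac{\mathrm{Den}(L_\ell,\mu,T)}{\nu_\ell(L)}.$$
Choose $x\in\mu+L_\ell^n$, so that this number is nonzero. Comparing with (6.3) and using Lemma 2.2(b), we get
$$\frac{\mathrm{Den}_\Lambda(H_\ell,\Lambda)}{|\Sigma_\ell|\,\nu_\ell(H)}=\frac1{\nu_\ell(L)}\qquad\text{for every }\ell.$$
Together with (6.1), (6.2) and (6.4), this proves Theorem A. ∎
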